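\documentclass[11pt,oneside,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{corA}[thmA]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[lemma]{Example}
\newtheorem*{con}{Conventions}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbf{P}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\hX}{\widehat{X}}
\newcommand{\hT}{\widehat{T}}
\DeclareMathOperator{\Ker}{Ker}

\title[Symmetric differentials in small codimension]{Twisted symmetric differentials on smooth subvarieties of small codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

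\begin{document}

\begin{abstract}
We extend results of Etesse on twisted symmetric differentials from complete intersections to arbitrary smooth subvarieties $X\subset\P^N$ of small codimension $c$. We first prove that, if $3dc\le N$, then $X$ behaves like a complete intersection up to degree $d$: it is $d$-normal, and its minimal equations of degree at most $d$ have independent differentials along $X$. We then compute $H^0(X,S^m\Omega_X(m+j))$ for all $m$ and $0\le j\le d-2$, which gives the sharp Br\"uckmann--Rackwitz vanishing theorem for $X$. Finally, we prove that $\bigoplus_m H^0(X,S^m\Omega_X(m))$ is the symmetric algebra on the quadrics containing $X$ whenever $N\ge 4c-2$, and in the full range $N\ge 3c-1$ when $c\le 3$. An example shows that the bound $c<N/2$, valid for complete intersections, is not enough in general.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction.}

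The purpose of this paper is to describe the twisted symmetric differentials of a smooth non-degenerate subvariety $X\subset \P^N$ of small codimension $c$, without assuming that $X$ is a complete intersection.

Let us first review what is known. For complete intersections with $c<N/2$, Br\"uckmann and Rackwitz \cite{BR} proved that $H^0(X,S^m\Omega_X(m+j))=0$ if $m>j$ and $X$ lies on no hypersurface of degree at most $j+2$. Etesse \cite{Et} gave explicit complexes computing the cohomology of twisted symmetric powers of $\Omega_X$. He showed that this vanishing theorem is optimal, and established for these complete intersections an isomorphism of algebras
\begin{equation}\label{eq:Q}\tag{Q}
\bigoplus_{m\ge0}H^0(X,S^m\Omega_X(m))\simeq S^\bullet H^0(\P^N,\I_X(2)),
\end{equation}
in which quadrics have degree $2$. Much less is known for other subvarieties. Schneider \cite{Sch} proved the vanishing for $j<0$. Bogomolov and De Oliveira \cite{BD} identified the left-hand side of \eqref{eq:Q} with an algebra of polynomials when $N\ge 3c-1$. In that range, De Oliveira and Langdon \cite{DL} proved \eqref{eq:Q} for complete intersections and in codimension two. Etesse asks whether the Br\"uckmann--Rackwitz theorem holds for all smooth subvarieties with $c<N/2$. In view of Hartshorne's conjecture, he also asks whether symmetric differentials detect the hypersurfaces containing $X$ for every smooth $X$ with $c<N/3$.

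These questions depend on the equations of low degree of $X$, and on its $d$-normality, that is, on the surjectivity of $H^0(\P^N,\O(d))\to H^0(X,\O_X(d))$. Linear normality is Zak's theorem \cite{Zak}, and quadratic normality is studied in \cite{PLS}. In codimension two there are strong results of Ran \cite{Ran1,Ran2} and Alzati--Ottaviani \cite{AO}. In arbitrary codimension, Brandigi \cite{Br} proved $d$-normality under a bound quadratic in $d$, assuming that the $(d+1)$-secant lines fill $\P^N$. Gruson and Peskine \cite{GP} conjecture that these lines do fill $\P^N$ when $X$ lies on no hypersurface of degree $d$ and $N$ exceeds roughly $(d+2)c$. Other work on Hartshorne's conjecture, such as \cite{BEL} or \cite{deg}, assumes a bound on the degree of $X$ or of all its equations. We make no such assumption.

We now describe our results. In Section \ref{s:lines}, we study the lines through a given point that have high contact with $X$. In Section \ref{s:eq}, we use them to prove a truncated form of Hartshorne's conjecture.

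\begin{thmA}\label{A}
Let $X\subset\P^N$ be a smooth non-degenerate subvariety of codimension $c$, and let $d\ge1$ satisfy $3dc\le N$. Let $P_1,\dots,P_r$ be the elements of degree at most $d$ in a minimal system of generators of the homogeneous ideal of $X$.
\begin{enumerate}
\item The differentials of $P_1,\dots,P_r$ are linearly independent at every point of $X$.
\item Every point of $\{P_1=\dots=P_r=0\}\setminus X$ lies on a line meeting $X$ at some point with multiplicity at least $d+1$.
\item The variety $X$ is $k$-normal for all $k\le d$.
\end{enumerate}
\end{thmA}

Item (1) gives, at all points and for all $k\le d$, the condition called $(CI)_k$ by Landsberg \cite{La2}. Item (2) with $r=0$ gives the filling statement conjectured in \cite{GP}, under the stronger bound $N\ge3dc$.

In Section \ref{s:sections}, we deduce that the description of symmetric differentials by the operator $\delta=\sum x_i\,\partial/\partial v_i$, which is the starting point of \cite{Et}, is valid on $X$. Let $I$ be the homogeneous ideal of $X$, and let $R_{j,m}$ be the part of bidegree $(j,m)$ in $(x,v)$ of
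\[
R=\C[x_0,\dots,x_N,v_0,\dots,v_N]\big/\big(P(x),\ dP_x(v)\ :\ P\in I\big).
\]

\begin{thmA}\label{B}
Let $X\subset\P^N$ be a smooth non-degenerate subvariety of codimension $c$, and let $j\ge0$ satisfy $3(j+2)c\le N$. Then, for all $m\ge0$,
\[
H^0(X,S^m\Omega_X(m+j))\simeq\Ker\big(\delta\colon R_{j,m}\to R_{j+1,m-1}\big).
\]
\end{thmA}

\begin{corA}\label{C}
If $d\ge2$ and $3dc\le N$, then $X$ lies on no hypersurface of degree at most $d$ if and only if $H^0(X,S^m\Omega_X(m+d-2))=0$ for all $m\ge d-1$.
\end{corA}

In Section \ref{s:algebra}, we treat the case $j=0$ by an independent local argument, which gives a better bound. Let $\phi$ be the largest dimension of the singular locus of a hyperplane section of $X$. By Zak's theorem on tangencies, $0\le\phi\le c-1$.

\begin{thmA}\label{D}
Let $X\subset\P^N$ be a smooth non-degenerate subvariety of dimension at least $2$ and codimension $c$. The isomorphism \eqref{eq:Q} holds in each of the following cases:
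\begin{enumerate}
\item $N\ge 3c-1+\phi$, and in particular whenever $N\ge4c-2$;
\item $N\ge 3c-1$ and $c\le3$.
\end{enumerate}
\end{thmA}

We end with a projectively normal $X^8\subset\P^{14}$ that lies on no quadric but has $H^0(X,S^4\Omega_X(4))\neq0$. So the first of Etesse's questions has a negative answer, and a stronger bound than $c<N/2$ is unavoidable once the complete intersection hypothesis is dropped.

Two cases are not settled here. We do not know whether \eqref{eq:Q} always holds for $c\ge4$ and $3c-1\le N\le4c-3$. Moreover, Corollary \ref{C} answers Etesse's second question only for $d\le N/(3c)$. Removing the dependence on $d$ from Theorem \ref{A}(1) would prove that $X$ is a complete intersection.

\begin{con}
We work over $\C$, and $\P^N$ is the space of lines in $V=\C^{N+1}$. The subvariety $X$ is smooth, irreducible and non-degenerate, of codimension $c\ge1$ and dimension $n=N-c$. We write $h$ for the hyperplane class, $\hX\subset V$ for the cone over $X$, and $\hT_xX\subset V$ for the affine tangent space. These spaces form a vector bundle $\hT X$ on $X$. A point of $X$ and a lift of it to $\hX\setminus\{0\}$ are denoted by the same letter. For $y\in V$, $\partial_y$ is the derivative in the constant direction $y$.
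\end{con}

\section{Lines with high contact.}\label{s:lines}

\subsection{Reminder on subvarieties of small codimension.}
We use the following results.

\begin{itemize}
\item[(F1)] (Zak \cite{Zak}.) If $L\ne\P^N$ is a linear subspace, the set of points of $X$ whose embedded tangent space lies in $L$ has dimension at most $\dim L-n$.

\item[(F2)] Let $Z$ be a smooth irreducible projective variety of dimension $\nu\ge2$ spanning a $\P^M$, with $3\nu>2(M-1)$. For every $v$ in the span of $Z$, the set $\{z: v\in\hT_zZ\}$ is non-empty \cite{Zak} and connected \cite[Theorem 1.3]{BD}.

By generic smoothness of the tangent map, the second fundamental form at a general point of $Z$ is then a dominant quadratic map to the normal space in $\P^M$. Hence a linear form whose restriction to $Z$ vanishes to order $3$ at such a point vanishes on $Z$.

\item[(F3)] (Barth--Larsen, see \cite[\S3.2]{Laz}.) The map $H^i(\P^N,\Z)\to H^i(X,\Z)$ is bijective for $i\le N-2c$, and $X$ is simply connected if $N>2c$.

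\item[(F4)] (Simpson \cite[Theorems 1 and 2]{Sim}.) A slope-semistable reflexive sheaf on $X$ with $c_1=c_2=0$ in rational cohomology is a successive extension of flat vector bundles. It is therefore trivial if $X$ is simply connected.
\end{itemize}

\begin{lemma}\label{l:descent}
Let $\tau\colon W\to T$ be a proper morphism to a normal irreducible variety, with non-empty connected general fibre. Let $g$ be a regular function on $W$. There is a regular function $G$ on $T$ such that $g=G\circ\tau$ at all points of the components of $W$ that dominate $T$. If all fibres are connected, this holds at all points of $W$.
\end{lemma}

\begin{proof}
The function $g$ is constant on connected fibres. Its values on general fibres define a rational function $G$. This function is integral over $\O_T$ because $\tau$ is proper, so it is regular.
\end{proof}

\subsection{Contact loci.}\label{ss:contact}
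For $y\in V$ and $k\ge1$, let $Z^k_y\subset X$ be the subscheme defined by the polynomials $\partial_y^iP$, where $P\in I$ and $i<k$. Thus $x\in Z_y^k$ if and only if $P(x+ty)=O(t^k)$ for all $P\in I$. We also consider the closed subset
\[
W^k=\{(x,y,v)\in X\times V\times V\ :\ x\in Z^k_y,\ v\in\hT_xZ^k_y\},
\]
where $\hT_xZ_y^k$ is the affine Zariski tangent space. It is defined by requiring that $P(x+ty)$ and $\partial_vP(x+ty)$ be $O(t^k)$ for all $P\in I$.

If $H$ is homogeneous of degree $e$ near $x$, and $H(x+ty)=\sum H_it^i$, then
\begin{equation}\label{eq:rep}
H\big(x+t(y+sx)\big)=\sum_i H_i\,t^i(1+st)^{e-i}.
\end{equation}
Hence the conditions defining $W^k$ are preserved by the substitutions $y\mapsto\alpha y+\beta x$.

For the rest of this section we assume:
\begin{itemize}
\item[$(*)$] $2c<N$, $k\ge2$, $0\le r<c$, and $P_1,\dots,P_r\in I$ are forms of degree less than $k$ whose differentials are independent at every point of $X$.
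\end{itemize}
The non-degeneracy of $X$ is not used until Section \ref{s:eq}. Let $Y\subset V$ be the cone defined by $P_1,\dots,P_r$.

\begin{lemma}\label{l:Y}
The cone $Y$ is a normal irreducible complete intersection, and the singular locus $\Sigma$ of $\P Y$ has dimension less than $c-r$.
\end{lemma}

\begin{proof}
Every component of $\P Y$ meets $X$, and $\P Y$ is smooth of codimension $r$ along $X$. So $Y$ is an integral complete intersection. Put $e=c-r$. As $X$ lies in the smooth locus of $\P Y$, it has a class in $H^{2e}(\P Y,\Q)$, which restricts to zero outside $X$. By the Lefschetz theorem this class is a multiple of $h^e$, and the multiple is non-zero since $\deg X>0$. Hence $h^e|_\Sigma=0$, so $\dim\Sigma<e$. Normality follows from Serre's criterion.
\end{proof}

Let $y\in Y$ and $x\in Z_y^k$. Choose forms $f_1,\dots,f_c$ generating $\I_X$ near $x$, with $f_j=P_j$ for $j\le r$. Put $e_j=\deg P_j$ for $j\le r$, and $e_j=k$ for $j>r$. Define linear forms $\omega_{lj}\in V^*$ by
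\[
df_j(x+ty)=\sum_l t^l\omega_{lj}.
\]
In particular $\omega_{e_j-1,j}=dP_j(y)$ for $j\le r$. With $\omega_{-1,j}=0$, the differential of the function $(x,y)\mapsto\partial_y^lf_j(x)/l!$ is
\begin{equation}\label{eq:diff}
(\dot x,\dot y)\longmapsto\omega_{lj}(\dot x)+\omega_{l-1,j}(\dot y).
\end{equation}

For $i\le k$, the scheme $Z^i_y\subset\P^N$ is defined near $x$ by the equations $\partial_y^lf_j$ with $l<\min(i,e_j)$. We call a point of $Z^i_y$ \emph{regular} if the differentials $\omega_{lj}$ of these equations are independent there. Equivalently, $Z_y^i$ is smooth of codimension $\sum_j\min(i,e_j)$ at that point. A regular point of $Z_y^i$ is a regular point of $Z_y^{i-1}$.

Every component of $Z^k_y$ has dimension at least $N-kc$, so
\begin{equation}\label{eq:conn}
Z^k_y\ \text{is connected or empty if } 2kc\le N.
\end{equation}
Note also that $x+ty\in Y$ for all $t$, since $P_j(x+ty)$ is $O(t^k)$ and has degree less than $k$.

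\subsection{Regularity of a general contact locus.}
Formula \eqref{eq:diff} shows that differentiating in $y$ instead of $x$ shifts the index $l$. The next lemma exploits this shift.

\begin{lemma}\label{l:shift}
Let $S\subset Y$ be an irreducible subvariety, let $y\in S$ be general, and let $x$ be any point of $Z^i_y$, with $i\le k$. If $\sum_{l<i,\,j}\lambda_{lj}\omega_{lj}=0$, then $\sum_{l<i,\,j}\lambda_{lj}\omega_{l-1,j}$ vanishes on $T_yS$.
\end{lemma}

\begin{proof}
Stratify $\{(x,y)\in(\hX\setminus\{0\})\times S: x\in Z_y^i\}$ by smooth subvarieties. By generic smoothness, if $y$ is general, every $\dot y\in T_yS$ lifts to a vector $(\dot x,\dot y)$ tangent to the stratum through $(x,y)$. The forms \eqref{eq:diff} with $l<i$ vanish on this vector. Take their combination with coefficients $\lambda_{lj}$.
\end{proof}

Let $\ZZ\subset X\times Y$ be the family of the schemes $Z_y^k$. For $r=0$, the first assertion below is a form of the general projection theorem \cite{GP}.

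\begin{lemma}\label{l:general}
For general $y\in Y$, all points $x$ of $Z_y^k$ are regular, and the projection $\ZZ\to X$ is smooth at $(x,y)$.
\end{lemma}

\begin{proof}
Let $K$ be the space of linear relations $(\lambda_{lj})_{l<e_j}$ among the $\omega_{lj}$ at $x$. The conormal space of $Y$ at $y$ has basis $(\omega_{e_j-1,j})_{j\le r}$. By Lemma \ref{l:shift}, each $\lambda\in K$ therefore determines a unique $\lambda'\in K$ such that
\[
\lambda'_{lj}=\lambda_{l+1,j}\quad(l<e_j-1),\qquad \lambda'_{k-1,j}=0\quad(j>r).
\]
Suppose that $K\ne0$, and let $\lambda$ be an eigenvector of $\lambda\mapsto\lambda'$, with eigenvalue $t$. Then $\lambda_{lj}=t^l\lambda_{0j}$. Since the $\omega_{0j}$ are independent, $t\ne0$, and so $\lambda_{0j}=0$ for $j>r$. The relation reads
\[
\sum_{j\le r}\lambda_{0j}\,dP_j(x+ty)=0.
\]
The vector $p=x+ty$ is non-zero because $y\notin\hX$. It gives a point of $\Sigma$, and $p\in\hT_xX$ because $k\ge2$.

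A point outside $X$ cannot lie on all tangent spaces of $X$. By Lemma \ref{l:Y}, the pairs $(p,x)\in\Sigma\times X$ with $p\in\hT_xX$ thus form a set of dimension at most $(c-r-1)+(n-1)$. The lines they span cover a set of dimension less than $n+c-r=\dim\P Y$. This contradicts the generality of $y$, so $K=0$.

Inside $X\times V$, the scheme $\ZZ$ is defined by the $\partial^l_yf_j(x)$ with $1\le l<e_j$ and by the $P_j(y)$. The differentials in $y$ of these equations are, up to non-zero constants, distinct members of the independent family $(\omega_{lj})_{l<e_j}$. Hence $\ZZ\to X$ is smooth at $(x,y)$.
\end{proof}

\section{Equations of low degree.}\label{s:eq}

\subsection{Setting up the induction.}
Until Section \ref{ss:proofA}, we assume that $X$ is not a complete intersection. Let $P_1,P_2,\dots$ be minimal generators of $I$, ordered by degree. Let $r_k$ be the number of those of degree at most $k$, and put
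\[
Y_k=\{P_1=\dots=P_{r_k}=0\}\subset V,\qquad \Lambda_k(y)=\langle dP_1(y),\dots,dP_{r_k}(y)\rangle\subset V^*.
\]
For a form $P$ of degree $e$, the linear form $dP(y)$ equals $\partial_y^{e-1}P/(e-1)!$. So the elements of $\Lambda_k(y)$ vanish on $Z_y^k$. The main point will be that no other linear form does.

\begin{proposition}\label{p:main}
If $k\ge1$ and $3kc\le N$, the following statements hold.
\begin{itemize}
\item[$(a_k)$] The differentials of $P_1,\dots,P_{r_k}$ are independent at every point of $X$.
\item[$(b_k)$] For general $y\in Y_{k-1}$, the space of linear forms vanishing on $Z^k_y$ is $\Lambda_k(y)$.
\item[$(c_k)$] For every $y\in Y_k$, the scheme $Z_y^{k+1}$ is non-empty.
\end{itemize}
\end{proposition}

For $k=1$, this follows from non-degeneracy and (F2). We now fix $k\ge2$ with $3kc\le N$, and assume the proposition for all smaller indices. Statement $(a_i)$ forces $r_i<c$: otherwise the beginning of the proof of Lemma \ref{l:Y} would show that $X$ is a complete intersection. So $(*)$ holds with $r=r_{k-1}$ and $Y=Y_{k-1}$, and we keep the notation of Section \ref{ss:contact}.

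For $1\le i<k$, let $F_i$ be the conormal bundle of $X$ in $\P Y_i$. It has rank $c-r_i$, and we identify the fibres at $x$ of its twists with $(\hT_xX)^\perp/\Lambda_i(x)$. For $y\in Y_i$, the operator $\partial^i_y/i!$ induces, by the Leibniz rule, a section of $F_i^\vee(-i)$ on $Z_y^i$. Its zero scheme is $Z_y^{i+1}$.

\begin{lemma}\label{l:chern}
For $1\le i<k$, the top Chern class of $F_i(i)$ is a non-zero multiple of $h^{c-r_i}$.
\end{lemma}

\begin{proof}
It is a multiple of $h^{c-r_i}$ by (F3), since $N\ge4c$. Take $y\in Y_i$ general. By $(c_i)$ and Lemma \ref{l:general}, $Z_y^{i+1}$ is non-empty, and along it all the successive zero schemes $Z_y^l$, $l\le i+1$, are smooth of the expected dimension. Localized top Chern classes \cite[\S14.1]{Ful} give
\[
0\ne[Z^{i+1}_y]=\prod_{l=1}^ic_{\mathrm{top}}(F_l^\vee(-l)).\qedhere
\]
\end{proof}

Let $y\in Y$ and $i\le k$. Denote by $B^i_y$ the set of non-regular points of $Z_y^i$. On $Z_y^i\setminus B_y^i$, the forms $\omega_{lj}$ with $l<i$ span a subbundle $C^i$ of $V^*\otimes\O$, namely the conormal bundle of $Z_y^i$ twisted by $\O(1)$. For $i\ge2$, the conormal sequence of $Z^i_y\subset Z_y^{i-1}\subset\P^N$ is
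\begin{equation}\label{eq:theta}
0\to C^{i-1}\to C^i\xrightarrow{\ \theta_i\ }F_{i-1}(i)\to0,\qquad
\theta_i\Big(\sum\lambda_{lj}\omega_{lj}\Big)=\sum_j\lambda_{i-1,j}\,df_j(x).
\end{equation}
The map $\theta_i$ kills $\Lambda_{i-1}(y)$, and sends $dP(y)$ to the class of $dP(x)$ when $P\in I$ has degree $i$.

\subsection{Singularities of special contact loci.}
We need to control $Z_y^k$ also when $y$ lies on $\hX$. For $\omega\in V^*$, put
\[
D_y^i(\omega)=\{x\in Z^i_y\setminus B^i_y\ :\ \omega\in C^i_x\}.
\]

\begin{lemma}\label{l:estimate}
Let $S$ be $\hX$ or $Y$, and let $y\in S$ be general. Then:
\begin{enumerate}
\item $\dim B_y^i<2(i-1)c$ for $1\le i\le k$;
\item $\dim D_y^i(\omega)<(2i-1)c$ for $1\le i<k$ and every $\omega\notin\Lambda_i(y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $i=1$, the set $B^1_y$ is empty and (2) is (F1). We prove the two statements alternately. For $2\le i<k$, let $\bar\theta_i\colon C^i\to F_i(i)$ be the composition of $\theta_i$ with the quotient map. Let $\bar\theta_1$ be the identity of $C^1=F_1(1)$. These maps kill $\Lambda_i(y)$.

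Assume (1) and (2) for some $i<k$, and let $x\in B^{i+1}_y\setminus B_y^i$. There is a relation $\sum_{l\le i,\,j}\lambda_{lj}\omega_{lj}=0$ in which $\lambda_{ij}\neq0$ for some $j>r_i$. By Lemma \ref{l:shift}, the form $\omega=\sum\lambda_{lj}\omega_{l-1,j}\in C^i_x$ lies in the conormal space of $S$ at $y$, which has dimension at most $c$. Moreover $\bar\theta_i(\omega)\ne0$, so $\omega\notin\Lambda_i(y)$. Thus $B^{i+1}_y\setminus B_y^i$ is covered by a family of sets $D_y^i(\omega)$ with at most $c-1$ parameters. This gives (1) for $i+1$.

Now let $2\le i<k$, and assume (1) for $i$ and (2) for $i-1$. Suppose that $\omega\notin\Lambda_i(y)$ and that $D_y^i(\omega)$ has a component $D$ of dimension at least $(2i-1)c$. Since $\overline D\setminus D\subset B_y^i$, a general linear section of $\overline D$ of dimension $c-r_i$ is contained in $D$. By Lemma \ref{l:chern}, the section $\bar\theta_i(\omega)$ vanishes somewhere on it. Its zero set $D_0\subset D$ is therefore non-empty, and so has codimension at most $c-r_i$.

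By \eqref{eq:theta}, for $x\in D_0$ there are unique scalars $a_j(x)$ such that
\[
\omega-\sum_{r_{i-1}<j\le r_i}a_j(x)\,dP_j(y)\in C_x^{i-1}.
\]
The morphism $(a_j)\colon D_0\to\C^{r_i-r_{i-1}}$ has a fibre of dimension at least $\dim D-c\ge(2i-2)c$. This fibre lies in $D_y^{i-1}(\omega')$ for some $\omega'\notin\Lambda_{i-1}(y)$, a contradiction.
\end{proof}

\subsection{The inductive step.}
For $y\in Y$, write $Z_y=Z^k_y$ and $\theta=\theta_k$. Let $G_y\subset V^*$ be the space of linear forms vanishing on the scheme $Z_y$. By $(c_{k-1})$, Lemma \ref{l:general} and \eqref{eq:conn}, there is a dense open cone $U$ in the smooth locus of $Y\setminus\hX$ with the following properties:
\begin{itemize}
\item for $y\in U$, the scheme $Z_y$ is smooth and irreducible, of dimension at least $N-kc\ge 2N/3$, and all its points are regular;
\item the dimension $a$ of $G_y/\Lambda_{k-1}(y)$ is constant on $U$;
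\item the part $\ZZ_U$ of $\ZZ$ over $U$ is irreducible, and smooth over $X$.
\end{itemize}
In particular, (F2) applies to $Z_y$ for $y\in U$.

\medskip
\noindent\textbf{Step 1: proof of $(a_k)$.}
Let $y\in U$ be general and $\omega\in G_y\setminus\Lambda_{k-1}(y)$. The section $\theta(\omega)$ of $F_{k-1}(k)|_{Z_y}$ can vanish only on $D_y^{k-1}(\omega)$. By Lemma \ref{l:estimate}, this set has dimension less than $(2k-3)c<\dim Z_y-c$. As $F_{k-1}$ has rank at most $c$, the section vanishes nowhere. Therefore $\theta(G_y)$ is a trivial subbundle of rank $a$ of $F_{k-1}(k)|_{Z_y}$.

Let $Q$ be a non-zero linear combination of the generators of degree $k$. Since $Y$ is reduced, $Q(y)\ne0$ for general $y\in Y$. By Euler's formula, $dQ(y)\notin\Lambda_{k-1}(y)$. So the section $dQ$ of $F_{k-1}(k)$ has no zero on $Z_y$. If it had a zero on $X$, its zero set would have dimension at least $N-2c$, and would meet $Z_y$ because $N\ge(k+2)c$. This proves $(a_k)$.

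\medskip
\noindent\textbf{Step 2: specialization to $X$.}
Let $x\in\hX$ be general, and let $y$ tend to $x$ along a curve in $Y$ meeting $U$. We claim that the limit $G$ of $G_y$ in the Grassmannian is $G_x$.

By Lemma \ref{l:estimate}, $\dim B_x^k<N-kc$. So every component of $Z_x$ contains regular points, and has codimension $\sum e_j$ in $\P^N$. Now $Y$ is smooth at $x$, and $\ZZ\subset\P^N\times Y$ is locally defined by $\sum e_j$ equations. Hence $\ZZ\to Y$ is flat along $Z_x$, which gives $G\subset G_x$.

Conversely, by (F2), the image of $W^k$ in $V\times V$ contains $\{y\}\times G_y^\perp$ for $y\in U$. This image is closed. So every $v\in G^\perp$ lies in some Zariski tangent space of $Z_x$, hence in $G_x^\perp$. This proves the claim. In particular, $G_x/\Lambda_{k-1}(x)$ has dimension $a$.

\medskip
\noindent\textbf{Step 3: the fibre of $\theta(G_y)$ at $x$ does not depend on $y$.}
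Let $(x,y)\in\ZZ_U$ be general. We show that this fibre is $G_x/\Lambda_{k-1}(x)$. Both spaces have dimension $a$, so one inclusion suffices.

Let $\omega=\sum\lambda_{lj}\omega_{lj}\in G_y$. Choose homogeneous rational functions $h_j$ of degree $k-\deg f_j$, regular at $x$, such that $h_j(x+ty)=\sum_l\lambda_{lj}t^{k-1-l}$. Put $\rho=\sum h_jf_j$, and for $s\in\C$ put
\[
\ell_s=\frac{\partial_{y+sx}^{k-1}\rho}{(k-1)!},\qquad \omega_s=d\ell_s(x)\in V^*.
\]
Then $\omega_0=\omega$, and the value of $\theta(\omega)$ at $x$ is the class of $d\rho(x)$.

The function $\ell_s$ is homogeneous of degree $1$ and vanishes on $Z_{y+sx}$. Hence the restriction of $\omega_s$ to $Z_{y+sx}$ vanishes to order $2$ at $x$, with quadratic part
\[
v\longmapsto-\tfrac12\,\partial_v^2\ell_s(x),\qquad v\in\hT_xZ_{y+sx}=\hT_xZ_y.
\]
The number $\partial_v^2\ell_s(x)$ is the coefficient of $t^{k-1}$ in \eqref{eq:rep} for $H=\partial^2_v\rho$, which has degree $e=k-2$. The terms of \eqref{eq:rep} with $i\le k-2$ are polynomials in $t$ of degree at most $k-2$. So this coefficient is $H_{k-1}$, independently of $s$. (This is the classical identity of Bol.)

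For $s=0$ the quadratic part is zero, since $\omega\in G_y$. Hence it is zero for all $s$. For general $s$, the pair $(x,y+sx)$ is again a general point of $\ZZ_U$, so (F2) gives $\omega_s\in G_{y+sx}=G_{x+y/s}$. By Euler's formula, $s^{1-k}\omega_s$ tends to $d\rho(x)$ as $s\to\infty$. Step 2 yields $d\rho(x)\in G_x$, as required.

\medskip
\noindent\textbf{Step 4: a trivial subsheaf of $F_{k-1}(k)$.}
Let $M\subset F_{k-1}(k)$ be the saturated subsheaf of rank $a$ whose general fibre is $G_x/\Lambda_{k-1}(x)$. It is reflexive. It is a subbundle outside codimension $2$, and locally free outside codimension $3$. Since $\ZZ_U\to X$ is smooth, these exceptional sets meet a general $Z_y$ in codimension at least $2$ and $3$ respectively.

Let $\Gamma$ be a general surface linear section of a general $Z_y$. Then $M$ is locally free along $\Gamma$. By Steps 1 and 3, $M|_\Gamma$ is trivial outside a finite set, hence trivial. By (F3), $c_1(M)$ and $c_2(M)$ are multiples of $h$ and $h^2$, so they vanish.

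If $M'\subset M$ has rank $b>0$, the map $\det M'\to\bigwedge^bM$ is defined wherever $M$ is locally free. It is non-zero on a general $\Gamma$, since these surfaces cover a dense subset of $X$. So $c_1(M')$ is a non-positive multiple of $h$. Thus $M$ is semistable, and (F3) and (F4) give $M\simeq\O_X^{\oplus a}$.

\medskip
\noindent\textbf{Step 5: proof of $(b_k)$.}
Let $\mu\in H^0(X,F_{k-1}(k))$. Locally, $\mu$ is the class of $d\rho$ for a section $\rho$ of $\I_X(k)$, unique modulo $\I_X^2+(P_1,\dots,P_r)$. The expressions $\partial_y^k\rho(x)/k!$ therefore define a regular function on $\ZZ$. By \eqref{eq:conn} and Lemma \ref{l:descent}, there is a form $Q_\mu$ of degree $k$ such that
\[
Q_\mu(y)=\partial_y^k\rho(x)/k!\qquad\text{for all }(x,y)\in\ZZ.
\]
Taking $y=x$ shows that $Q_\mu\in I$.

Differentiate this identity at $(x,y)\in\ZZ_U$ along the fibre of $\ZZ_U\to X$. By the proof of Lemma \ref{l:general}, the tangent space of this fibre is $(C^{k-1}_x)^\perp$. We obtain
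\[
dQ_\mu(y)\equiv\partial_y^{k-1}d\rho(x)/(k-1)!\pmod{C_x^{k-1}},
\]
that is, $\theta(dQ_\mu(y))=\mu(x)$. If $\mu$ runs through a basis of $H^0(X,M)$ and $(x,y)$ is general, we get $a$ elements of $\Lambda_k(y)$ that are independent modulo $\Lambda_{k-1}(y)$. Hence $G_y=\Lambda_k(y)$.

\medskip
\noindent\textbf{Step 6: proof of $(c_k)$.}
By $(a_k)$ and Lemma \ref{l:Y}, $Y_k$ is an integral complete intersection. Let $y_0$ be a smooth point of it. Near $y_0$, the spaces $\Lambda_k(y)^\perp$ form a vector bundle. By $(b_k)$ and (F2), the closed image of $W^k$ in $V\times V$ contains $\{y\}\times\Lambda_k(y)^\perp$ for general $y\in Y$, hence also for $y=y_0$. By Euler's formula it contains $(y_0,y_0)$. But $(x,y_0,y_0)\in W^k$ means that $x\in Z_{y_0}^{k+1}$. So $Z_y^{k+1}$ is non-empty for $y$ in a dense subset of $Y_k$, and thus for all $y\in Y_k$ by properness. This completes the proof of Proposition \ref{p:main}.\qed

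\subsection{Proof of Theorem \ref{A}.}\label{ss:proofA}
If $X$ is a complete intersection, (1) and (3) are classical. Item (2) holds because $Z_y^{d+1}$ is then defined by at most $(d+1)c\le N$ forms of positive degree.

Otherwise, (1) and (2) are $(a_d)$ and $(c_d)$. For (3), we extend sections along lines of high contact, in the spirit of \cite{Ran2,Br}. The case $k=1$ is Zak's theorem, so let $2\le k\le d$ and $g\in H^0(X,\O_X(k))$. If $x\in Z_y^{k+1}$, then $g(x+ty)$ is well defined modulo $t^{k+1}$. Its coefficient of $t^k$ is a regular function on $\{(x,y)\in X\times Y_k:x\in Z_y^{k+1}\}$, homogeneous of degree $k$ in $y$.

The fibres over $Y_k$ are non-empty by $(c_k)$. They are connected by \eqref{eq:conn}, since $2(k+1)\le3k$. By Lemma \ref{l:descent}, this function equals $G(y)$ for a form $G$ of degree $k$. Taking $y=x$ gives $G|_X=g$.\qed

\section{Global sections of twisted symmetric powers of the cotangent bundle.}\label{s:sections}

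\subsection{Description by polynomials.}
The Euler sequence gives an exact sequence
\[
0\to S^m\Omega_X(m+j)\to S^m(\hT X)^\vee(j)\xrightarrow{\ \delta\ }S^{m-1}(\hT X)^\vee(j+1).
\]
Theorem \ref{B} therefore follows from the next proposition, applied with $k=j+1$ and $k=j+2$.

\begin{proposition}
If $k\ge1$ and $3kc\le N$, the natural map
\[
R_{k-1,m}\to H^0\big(X,S^m(\hT X)^\vee(k-1)\big)
\]
is bijective for all $m\ge0$.
\end{proposition}

\begin{proof}
If $X$ is a complete intersection, then $\hT X\subset\P^N\times V$ is cut out by $2c<N$ equations, and the claim follows from their Koszul complex. The case $k=1$ is \cite[Corollary 1.4]{BD}. So we assume that $k\ge2$ and that $X$ is not a complete intersection.

Let $T\subset V\times V$ be the scheme of pairs $(y,v)$ defined by $P_i(y)$ for $i\le r_{k-1}$ and $\partial_vP_i(y)$ for $i\le r_k$. The part of bidegree $(k-1,m)$ of its coordinate ring is $R_{k-1,m}$. By $(a_k)$, the cone of vectors $y$ where $dP_1(y),\dots,dP_{r_k}(y)$ are dependent meets $\hX$ at most in $0$, so it has dimension at most $c$. Away from this cone, $T$ is a vector bundle over a smooth open subset of $Y_{k-1}$. The rest of $T$ has dimension at most $N+1+c$, whereas every component of $T$ has dimension at least $2N+2-2c$. Hence $T$ is a normal irreducible complete intersection.

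The projection $W^k\to V\times V$ takes values in $T$, because a polynomial in $t$ of degree less than $k$ which is $O(t^k)$ is zero. By $(b_k)$ and (F2), the general fibre of $W^k\to T$ is non-empty and connected.

View a section $\sigma$ of $S^m(\hT X)^\vee(k-1)$ as a function of $(x,v)$ of bidegree $(k-1,m)$. For $(x,y,v)\in W^k$, the series $\sigma(x+ty,v)$ is well defined modulo $t^k$. Its coefficient of $t^{k-1}$ is a regular function $\tilde\sigma$ on $W^k$. If $\sigma$ comes from $G\in R_{k-1,m}$, then $\tilde\sigma(x,y,v)=G(y,v)$. As $T$ is reduced and $W^k\to T$ is onto, this proves injectivity.

For surjectivity, let $W_0$ be the union of the components of $W^k$ that dominate $T$. Lemma \ref{l:descent} gives $G\in R_{k-1,m}$ with $\tilde\sigma(x,y,v)=G(y,v)$ on $W_0$. The substitutions $y\mapsto\alpha y+\beta x$ with $\alpha\neq0$ form a connected group, so they preserve each component of $W^k$ (with $x$ taken in $\hX\setminus\{0\}$). Hence $(x,y,v)\in W_0$ implies $(x,x,v)\in W_0$, and then
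\[
G(x,v)=\tilde\sigma(x,x,v)=\sigma(x,v).
\]

It remains to show that $W_0\to\hT X$ is dominant. Let $v\in V$ be general. By Lemma \ref{l:general} and \eqref{eq:conn}, $X'=Z_v^2$ is smooth and irreducible of codimension $2c$. The forms $P_i$ ($i\le r_{k-1}$) and $\partial_vP_i$ ($i\le r_k$) are part of a regular system of local equations for $X'$, so they satisfy $(*)$ for $X'$. They define the fibre $T_v$ of $T$ over $v$. The $k$th contact locus of $X'$ with respect to $y\in T_v$ is the fibre of $W^k$ over $(y,v)$. For general $y\in T_v$, this fibre is non-empty and lies in $W_0$. By Lemma \ref{l:general} applied to $X'$, these fibres cover a dense subset of $X'$. This proves dominance.
\end{proof}

\subsection{Application: vanishing and non-vanishing.}
We prove Corollary \ref{C}. By the representation theory of $\mathfrak{sl}_2$, the map $\delta\colon\C[x,v]_{j,m}\to\C[x,v]_{j+1,m-1}$ is injective for $m>j$, and bijective for $m=j+1$. If $X$ lies on no hypersurface of degree at most $d$, then $R_{j,m}=\C[x,v]_{j,m}$ for $j\le d-1$. The vanishing follows from Theorem \ref{B}.

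For the converse we use the construction of \cite{Et}. Let $P\in I$ be non-zero of minimal degree $e\le d$. If $e=2$, then $P(v)$ gives a non-zero section of $S^2\Omega_X(2)$. If $e\ge3$, let $G\in\C[x,v]_{e-2,e-1}=R_{e-2,e-1}$ be the solution of $\delta G=v_0^{e-3}\,dP_x(v)$. By Theorem \ref{B}, it gives a non-zero section of $S^{e-1}\Omega_X(2e-3)$. In both cases, multiply by the $(d-e)$th power of a non-zero section of $\Omega_X(2)$.\qed

\section{The algebra $\bigoplus_m H^0(X,S^m\Omega_X(m))$.}\label{s:algebra}

Except in Example \ref{ex}, we now assume only that $n\ge2$ and $N\ge3c-1$, so that (F2) applies to $X$. At a point $x\in X$, choose affine coordinates $(u,w)\in\C^n\times\C^c$ in which $X$ is the graph
\[
w=f(u)=f_2(u)+f_3(u)+\cdots,
\]
with $f_i$ homogeneous of degree $i$. The map $f_2\colon\C^n\to\C^c$ is the second fundamental form. We write $(f_2)$ for the ideal generated by its components.

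\subsection{Reformulation in terms of multiplicities.}

\begin{lemma}\label{l:mult}
The algebra $\bigoplus_m H^0(X,S^m\Omega_X(m))$ is isomorphic to $\bigoplus_m H^0(\P^N,\I_X^m(2m))$, graded by the degree of polynomials.
\end{lemma}

\begin{proof}
By \cite[Proposition 1.5]{BD}, $H^0(X,S^e\Omega_X(e))$ is the space of forms $F$ of degree $e$ such that, at every $x\in X$, the polynomial $F(u,0)$ is homogeneous of degree $e$. Let $F\ne0$ be such a form, and let $m$ be its multiplicity along $X$. At a general point $x$, the lowest-order term of $F$ is a non-zero form $\Phi(w)$ of degree $m$, and
\[
F(u,0)=\Phi(-f_2(u))+O(|u|^{2m+1}).
\]
Since $f_2$ is dominant by (F2), we get $e=2m$.

Conversely, if $F\in H^0(\I_X^m(2m))$, then $F(u,0)$ has order at least $2m$ and degree at most $2m$. So it is homogeneous of degree $2m$.
\end{proof}

\subsection{A local criterion.}
The next proposition extracts quadrics from a polynomial $F$ as above. Its conditions in orders $3$, $4$ and $5$ correspond to Landsberg's generalized Monge system \cite{La2}. Here they are forced by the existence of $F$.

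\begin{proposition}\label{p:local}
If the components of $f_2$ form a regular sequence at a general point of $X$, then \eqref{eq:Q} holds.
\end{proposition}

\begin{proof}
The ring $\C[u]$ is a free graded module over the polynomial ring $\C[f_2]$. Expanding in a homogeneous basis, we see that for every $\zeta\in\C^c$ and $l\ge1$,
\begin{equation}\label{eq:top}
\text{the top-degree part of an element of }(f_2+\zeta)^l\text{ lies in }(f_2)^l.
\end{equation}
In particular, a non-zero element of $(f_2+\zeta)^l$ has degree at least $2l$.

A quadric containing $X$ and singular at $x$ is a quadratic form $b(u,w)$ with $b(u,f(u))=0$. The terms of order $2$, $3$ and $4$ of this identity show that $b=0$, since the components of $f_2$ have no linear syzygy and are algebraically independent. So a basis of $H^0(\I_X(2))$ has independent differentials at $x$, and is algebraically independent. By Lemma \ref{l:mult}, it remains to write each non-zero $F\in H^0(\I^m_X(2m))$, $m\ge1$, as a polynomial in quadrics containing $X$.

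In $\C[[u,w]]$, give $u$ weight $1$ and $w$ weight $2$. The initial form of a series is its part of lowest weight. Let $J=(w-f(u))$ and $z=w-f_2(u)$. Initial forms of elements of $J^m$ lie in $(z)^m$.

By the proof of Lemma \ref{l:mult}, $F$ has multiplicity exactly $m$ at a general point $x$. Its initial form there is $\Phi(z)$, with $\Phi$ of degree $m$. After a linear change of $w$, we may assume that $\Phi$ involves only $z_1,\dots,z_a$, and that its partial derivatives $\Phi_1,\dots,\Phi_a$ are linearly independent.

Let $q=(q_1,\dots,q_a)$ be polynomials of degree at most $2$ with initial forms $z_1,\dots,z_a$. At first we take $q_i=z_i$. Put
\[
g_i(u)=q_i(u,f(u)),\qquad \Psi=F-\Phi(q-g).
\]
Since $q_i-g_i\in J$, we have $\Psi\in J^m$. If $g=0$ and $\Psi=0$, we are done. Otherwise, let $l\ge1$ be the largest integer such that all $g_i$ have order at least $l+2$ and $\Psi$ has weight at least $2m+l$. Let $\gamma_i$ be the part of degree $l+2$ of $g_i$, and let $\psi$ be the part of weight $2m+l$ of $\Psi$. They are not all zero. Written in the variables $(u,z)$, the polynomial $\psi$ lies in $(z)^m$, so it has degree at most $l$ in $u$.

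By Taylor's formula, the part of weight $2m+l$ of $F-\Phi(q)$ is
\begin{equation}\label{eq:weight}
\psi(u,z)-\sum_i\Phi_i(z)\gamma_i(u).
\end{equation}
Now $F-\Phi(q)$ is a polynomial in $(u,w)$ of degree at most $2m$. So its monomials of weight $2m+l$ lie in $(w)^l=(f_2+z)^l$.

Specialize $z$ to $\zeta\in\C^c$ in \eqref{eq:weight}, and apply \eqref{eq:top}. This gives $\sum\Phi_i(\zeta)\gamma_i\in(f_2)^l$ for all $\zeta$. By the independence of the $\Phi_i$, each $\gamma_i$ lies in $(f_2)^l$. If all the $\gamma_i$ were zero, then $\psi(u,\zeta)$ would lie in $(f_2+\zeta)^l$ and have degree less than $2l$, so $\psi$ would be zero too. Hence some $\gamma_i$ is non-zero. This forces $l+2\ge2l$, that is, $l\le2$.

For $l\le2$, we can write $\gamma_i=b_i(u,f_2(u))$, where $b_i(u,w)$ is a quadratic form of weight $l+2$. Replacing $q_i$ by $q_i-b_i$ raises the order of $g$. After at most two such replacements, either we are done or $g$ has order at least $5$. In the latter case no $\gamma_i$ with $l\le2$ can be non-zero, so again $g=0$ and $\Psi=0$. Thus the $q_i$ vanish on $X$, and $F=\Phi(q)$.
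\end{proof}

\subsection{Proof of Theorem \ref{D}(1).}
The following lemma is a version of Landsberg's rank restriction theorem \cite{La1}. The resulting bound $N\ge4c-2$ also appears in his study of osculating quadrics \cite[Theorem 6.26]{La2}.

\begin{lemma}\label{l:rank}
At a general point of $X$, the set
\[
E=\{(u,[\lambda])\in\C^n\times\P^{c-1}\ :\ u\ \text{lies in the kernel of the quadratic form }\lambda\cdot f_2\}
\]
has dimension at most $c-1+\phi$.
\end{lemma}

\begin{proof}
Let $\gamma$ be the map sending a point $(x,[\lambda])$ of the projectivized conormal bundle to the corresponding tangent hyperplane. Its fibres have dimension at most $\phi$, and $\Ker d\gamma$ is isomorphic to the kernel of $\lambda\cdot f_2$.

Stratify the source by smooth subvarieties on which this kernel has constant dimension. Consider a stratum dominating $X$, with general fibre of dimension $s$ over $X$ and kernel of dimension $\kappa$. It has codimension $c-1-s$. Generic smoothness for the restriction of $\gamma$ to it gives $\kappa-(c-1-s)\le\phi$. Hence $\kappa+s\le c-1+\phi$.
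\end{proof}

Suppose that the components of $f_2$ do not form a regular sequence at a general point. Then $\{f_2=0\}$ has a component of dimension at least $n-c+1$, along which $df_2$ is nowhere surjective. This component lies in the image of $E$. So $n-c+1\le c-1+\phi$, that is, $N\le3c-2+\phi$. Together with Proposition \ref{p:local}, this proves Theorem \ref{D}(1).\qed

\subsection{Proof of Theorem \ref{D}(2).}
The cases not covered by (1) are $c=2$, $n=3$, which is treated in \cite{DL}, and $c=3$, $n\in\{5,6\}$. In the latter, Proposition \ref{p:local} allows us to assume that $f_2$ is not a regular sequence at a general point.

\emph{Suppose first that all the quadrics $\lambda\cdot f_2$ are degenerate.} Then $X$ has dual defect $\epsilon>0$. By Ein \cite[\S2]{Ein}, it contains a line $L$ with $-K_X\cdot L=(n+\epsilon+2)/2$. This integer is at least $n-1$. By (F3), the Picard group of $X$ is generated by $\O_X(1)$, and $h^0(\O_X(1))=n+4$ by linear normality. The Kobayashi--Ochiai theorem excludes an index larger than $n-1$. So $X$ is a del Pezzo manifold of degree $5$. By Fujita's classification \cite[\S8]{Fuj}, it is the Grassmannian $G(2,5)\subset\P^9$ or a hyperplane section of it.

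In both cases the five Pl\"ucker quadrics generate $\I_X$. They define a morphism from the blow-up of $\P^N$ along $X$ to $\P^4$, sending a skew-symmetric matrix of rank $4$ to its kernel. This morphism is surjective, and its general fibre is the strict transform of a linear space, hence connected. Therefore $H^0(\I_X^m(2m))=S^m\C^5$, and \eqref{eq:Q} follows from Lemma \ref{l:mult}.

\emph{Suppose now that the net $\{\lambda\cdot f_2\}$ contains a non-degenerate quadric $q$.} We derive a contradiction. As $n\ge5$, the ring $\C[u]/(q)$ is factorial, and the other two generators of the net have a common linear factor in it. So the net is $\langle q,ll_1,ll_2\rangle$ for some linear forms $l,l_1,l_2$. Then $\dim E\ge n-1$, and Lemma \ref{l:rank} forces $n=5$.

Near a general point, we may choose the pencil $\langle ll_1,ll_2\rangle$ holomorphically. Let $\lambda(u)$ be a general local section of it, so that the quadratic form $\lambda(u)\cdot d^2f(u)$ is a product $l\,l'$ of linear forms depending on $u$. At $u=0$, let $K=\{l=l'=0\}$ be its kernel, of dimension $3$. Define a linear form $\beta$, which depends linearly on $\lambda(0)$, by
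\[
(\partial_v\lambda)\cdot d^2f(0)\equiv\beta(v)\,q\pmod{ll_1,\ ll_2}.
\]
If $\beta|_K$ vanished in general, the hyperplanes of our pencils would be tangent to $X$ along threefolds, contrary to (F1). So $\beta|_K\ne0$.

Differentiating $\lambda\cdot d^2f=ll'$ and restricting to $K$ gives
\[
\lambda\cdot d^3f(v,\cdot,\cdot)=-\beta(v)\,q\quad\text{on }K.
\]
Thus the one-form $q\beta$ is exact on $K$. Hence $dq\wedge\beta=0$ on $K$, and $q|_K$ is a multiple of $\beta^2$. As $q$ is non-degenerate on $\C^5$, its orthogonal $K^\perp$ equals $K\cap\Ker\beta$.

It follows that $\langle l,l'\rangle$ is isotropic for the dual form, for general $l'\in\langle l_1,l_2\rangle$. So $\langle l,l_1,l_2\rangle$ is isotropic, and has dimension $2$. Therefore $K$ does not depend on $\lambda$, and the whole pencil of tangent hyperplanes is stationary in the directions of $K^\perp$. By generic smoothness its base locus, a $\P^6$, is tangent to $X$ along a surface. This contradicts (F1).\qed

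\subsection{The bound $c<N/2$ is not enough.}

\begin{example}\label{ex}
In the space $\P^{27}$ of skew-symmetric $8\times8$ matrices, the locus of rank at most $4$ is arithmetically Gorenstein of codimension $6$. Its ideal is generated by the cubic Pfaffians, and its singular locus has codimension $15$ in $\P^{27}$. Its intersection with a general $\P^{14}$ is thus a smooth projectively normal variety $X$, with $c=6<N/2$, lying on no quadric.

The full Pfaffian $F$ is a quartic which is singular along $X$. As in the last paragraph of the proof of Lemma \ref{l:mult}, it defines a section of $S^4\Omega_X(4)$. A sum of two general matrices of rank $4$ is invertible, so $F$ does not vanish on the secant variety of $X$. Since $2n\geq N$, this variety is the union of the tangent spaces, by the Fulton--Hansen theorem \cite[\S3.4]{Laz}. So the section is non-zero. Both \eqref{eq:Q} and the Br\"uckmann--Rackwitz vanishing therefore fail for $X$.
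\end{example}

\end{document}
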